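# Infinitely many consecutive collision orbits in the planar circular restricted three-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frauenfelder and Zhao proved that below the first critical value the planar circular restricted three-body problem has either a periodic collision orbit or infinitely many consecutive collision orbits. We remove the alternative. For every mass ratio and every energy up to and including the first critical value, there are infinitely many consecutive collision orbits. The same holds for the regularized flow slightly above that value. The main tool is a new inequality: on a contact type hypersurface in $\mathbb R^4$, a connected Legendrian graph with no Reeb chord of length at most $\delta\le 1$ has first Betti number at most $C\delta^{-2}$.

## 1. Introduction

Let $0<\mu<1$, $O=(0,0)$, $E=(1,0)$, and
$$H(q,p)=\tfrac12|p|^2+p_1q_2-p_2(q_1-\mu)-\frac{1-\mu}{|q|}-\frac{\mu}{|q-E|}.$$
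Let $c_1=H(L_1)$ be the first critical value. A *consecutive collision orbit* is a solution $q:(0,\tau)\to\mathbb R^2\setminus\{O,E\}$ that tends to $O$ at both ends.

### Previous results

Frauenfelder and Zhao [FZ] proved that at each energy $c<c_1$ there is either a periodic collision orbit or an infinite set of consecutive collision orbits. Ruck [Ru] proved a version for symmetric orbits. Kang and Ruck [KR] extended the alternative to energies slightly above $c_1$, and obtained at least two consecutive collision orbits for generic parameters. Broćić and Frauenfelder [BF] gave another proof of the extended alternative. These Floer-theoretic arguments do not exclude that all the chords they find run along finitely many periodic orbits.

There are also perturbative and computer-assisted existence results for special parameters, for example [LL, GLS, CKM].

Colin, Hryniewicz and Rechtman [CHR] proved that if a Reeb flow has a $\partial$-strong Birkhoff section, then every Legendrian knot has infinitely many geometrically distinct chords, unless the flow has exactly two periodic orbits. In the restricted problem, global surfaces of section are known only in parts of the parameter range; see [AFFHK, LS1, LS2]. To my knowledge their existence for all $\mu$ and $c<c_1$, predicted by Birkhoff's conjecture, is open.

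### New results

**Theorem A.** *Let $0<\mu<1$.*

1. *For every $c\le c_1$ there are infinitely many consecutive collision orbits of energy $c$.*
2. *There is $\epsilon(\mu)>0$ such that, for every $c\in(c_1,c_1+\epsilon(\mu))$, infinitely many trajectories of the regularized flow run from a collision with $O$ to the next collision with $O$. In particular, infinitely many collision-free solutions of energy $c$ start at $O$ and end at a primary.*

*The same holds with $O$ and $E$ interchanged.*

No genericity, nondegeneracy or surface of section is assumed. We do not claim that the orbits are symmetric. In part 2 the regularized trajectories may bounce at $E$.

Theorem A follows from two general results. Let $\phi_t$ be a Reeb flow. A *chord* of a set $X$ is an orbit segment $\phi_{[0,\ell]}(x)$, of length $\ell>0$, with both endpoints in $X$. It is *primitive* if it does not meet $X$ at intermediate times. Periodic orbits are regarded as embedded circles, with their minimal periods.

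Throughout, $(M,\lambda)$ is of one of the following two kinds.

* **(a)** $M\subset(\mathbb R^4,\omega_0)$ is a closed connected hypersurface, and $\lambda$ is a contact form with $d\lambda=\omega_0|_M$. This includes every tight contact form on $S^3$.
* **(b)** $M$ is the radial graph over $S^3$ of a continuous positive function that is smooth outside a finite set, and $\lambda$ is the restriction of the radial Liouville form. In this case all contact forms, graphs and orbits are understood to live on the smooth part of $M$.

Case (b) is needed only for $c=c_1$.

**Theorem B.** *Let $L\subset M$ be a Legendrian knot with only finitely many primitive chords. In case (b), assume that the orbits through $L$ exist for all time. Then exactly two periodic orbits $\gamma_1,\gamma_2$ meet $L$, and:*

1. *the ratio of their periods is irrational;*
2. *both are rationally null-homologous, and $\operatorname{lk}(\gamma_1,\gamma_2)\neq0$;*
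3. *$\operatorname{lk}(P,\gamma_1)=\operatorname{lk}(P,\gamma_2)=0$ for every other rationally null-homologous periodic orbit $P$.*

This situation does occur: take the real circle in an irrational ellipsoid in $\mathbb C^2$.

Theorem B implies that in case (a) every Legendrian knot has infinitely many chords, counting iterates. For these manifolds, this answers a question in [CHR]. It partly answers their second question, whether finitely many geometrically distinct chords force exactly two periodic orbits.

A *Legendrian graph* is a finite graph, topologically embedded in $M$, whose closed edges are smooth immersed Legendrian arcs. Loops, multiple edges and tangencies at vertices are allowed.

**Theorem C.** *There is a constant $C=C(M,\lambda)$ such that every connected Legendrian graph $G$ with no chord of length at most $\delta\in(0,1]$ satisfies*
$$b_1(G)\le C\delta^{-2}.$$
*In case (b) we assume that the flow is defined on $G$ for $|t|\le\delta$.*

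### Method

If $L$ has finitely many primitive chords, its images under the flow can be assembled into Legendrian graphs that violate Theorem C, unless the situation of Theorem B occurs. Birkhoff's retrograde orbit rules out that situation.

Several ideas are borrowed. Sweeping a Legendrian by the Reeb and Liouville flows comes from Mohnke [Mo]. Ribbons of Legendrian graphs are due to Giroux. Section 2 combines Gromov's curves through many points with Ahlfors' length–area method. The deformation in Lemma 4 is a contact analogue of Lalonde–McDuff inflation.

## 2. A bound for symplectic products

Fix $\rho>1$ so close to $1$ that a Liouville flow identifies a bounded open neighbourhood $V$ of $M$ in $\mathbb R^4$ with $(\rho^{-3},\rho^3)\times M$. The form $\Lambda=r\lambda$ is a smooth primitive of $\omega_0$ on $V$. In case (b), the identification is radial and $\Lambda$ is the radial Liouville form. Put $V'=[\rho^{-1},\rho^2]\times M$.

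Embed a ball containing $V$ symplectically in $\mathbb{CP}^2$, and let $\kappa$ be the area of a line. We use the following classical facts [Gr, Ta, MS].

> For every compatible almost complex structure $J$ on $\mathbb{CP}^2$ and every set of at most $d(d+3)/2$ points, there is a $J$-holomorphic map $u:\Sigma\to\mathbb{CP}^2$ through these points. Here $\Sigma$ is a closed, possibly disconnected Riemann surface, $u$ is simple on each component, and the degrees $d_i\geq1$ of the components satisfy $\sum d_i\le d$. By adjunction, the $i$-th component has genus at most $(d_i-1)(d_i-2)/2$.

Thus $\Sigma$ has at most $d$ components, $u$ has area at most $d\kappa$, and $\chi(\Sigma)\ge-d^2$.

Fix a compatible structure $J_0$ and a compact neighbourhood $V''\subset V$ of $V'$. The monotonicity lemma gives $\hbar>0$ with the following property.

> **(M)** Suppose $J=J_0$ outside $V''$. Then every nonconstant $J$-holomorphic disc with boundary in $V'$ that is not contained in $V$ has area at least $\hbar$.

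**Proposition 1.** *Let $F$ be a compact connected oriented surface with boundary. Let $\beta$ be a $1$-form on $F$ with $d\beta>0$ and with positive integral over every boundary circle. Let $\Delta\subset\mathbb C$ be a closed round disc of area $a$ centred at $0$, and let $\beta_\Delta$ be a primitive of its area form. If there is an embedding $\iota:F\times\Delta\to V'$ with $\iota^*\Lambda=\beta+\beta_\Delta$, then*
$$-\chi(F)\le 22\Big(\frac{6\kappa}{a}+2+\frac{\kappa}{\hbar}\Big)^2+6 .$$

The bound does not depend on the area of $F$.

*Proof.* We suppress $\iota$ from the notation.

**Step 1: subsurfaces.** Let $F$ have genus $g$ and $b$ boundary circles, and set $K=\max(\lfloor g/3\rfloor,\lfloor b/5\rfloor)$. Then $-\chi(F)\le 11K+6$, so we may assume $K\geq1$.

Choose disjoint compact connected subsurfaces $F_1,\dots,F_K$, each of one of two types:

* genus three, with one boundary circle, which lies in the interior of $F$;
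* planar, bounded by five circles of $\partial F$ and one circle in the interior of $F$.

Call the circles of $\partial F$ *old* and the others *new*. Each $F_j$ has $\chi(F_j)\le-4$ and exactly one new circle.

Let $d$ be minimal with $d(d+3)/2\ge K$. Then $d^2\le2K$.

**Step 2: the almost complex structure.** Give the boundary circles of each $F_j$ disjoint collars with coordinates $(y,\theta)\in[0,1]\times\mathbb R/\mathbb Z$. Arrange that $y=1$ on the boundary and $d\beta=\sigma\,dy\wedge d\theta$ for a small constant $\sigma>0$. For $\sigma$ small there is $b_0>0$ such that $\int\beta\ge b_0$ on every circle $\{y=\text{const}\}$ in an old collar.

Let $r_\Delta$ be the radius of $\Delta$. Choose $N$ so large that $\ell:=2d\kappa/\sqrt{\sigma N}$ satisfies
$$\ell\le r_\Delta/4,\qquad \ell^2<b_0 .$$
Give $F_j$ a positively oriented complex structure for which $w=Ny+i\theta$ is holomorphic on the collars. Choose a compatible $J$ that is the product structure on each $F_j\times\Delta$ and equals $J_0$ outside $V''$.

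Pick $x_j\in F_j$ outside the collars. Let $u:\Sigma\to\mathbb{CP}^2$ be a curve as above through the $K$ points $(x_j,0)$. On $\Omega_j=u^{-1}(\operatorname{int}F_j\times\operatorname{int}\Delta)$ write $u=(\pi,z)$. Both $\pi$ and $z$ are holomorphic.

Call $j$ *good* if $z|_{\Omega_j}$ has area less than $a/2$, counted with multiplicity. At least $K-2d\kappa/a$ indices are good.

**Step 3: a good index gives a branched cover.** Fix a good $j$. Let $\ell(y)$ be the integral of $|dz|$ over the part of $\Omega_j$ lying over the collar circles at height $y$. The coarea formula and the Cauchy–Schwarz inequality, applied over the collars, give
$$N\int_0^1\ell(y)\,dy=\int|z'|\,|(w\circ\pi)'|\le(d\kappa)^{1/2}\,(Nd\kappa/\sigma)^{1/2}.$$
So there is a regular value $y_0\in(0,1)$ of $y\circ\pi$ with $\ell(y_0)\le\ell$.

Put $F_j'=F_j\setminus\{y>y_0\}$ and $Q=u^{-1}(F'_j\times\operatorname{int}\Delta)$. Then $Q$ is a surface with boundary $\pi^{-1}(\partial F_j')$, the map $z:Q\to\operatorname{int}\Delta$ is proper, and $\int_{\partial Q}|dz|\le\ell$.

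Discard the radii in $(0,r_\Delta)$ that $|z|$ attains on $\partial Q$. They form a set of measure at most $\ell$. Also discard the countably many radii attained on components of $\Omega_j$ where $z$ is constant.

For a remaining radius $r$, the set $z(Q)\cap\{|z|=r\}$ is closed in the circle by properness, and open by the open mapping theorem. It is therefore empty or the whole circle. If it were always the whole circle, $z(Q)$ would have area at least $a-2\pi r_\Delta\ell\ge a/2$, and $j$ would not be good. Hence $z(Q)$ misses some circle $\{|z|=r\}$.

It follows that $S_j=Q\cap\{|z|<r\}$ is a compact surface. It is nonempty, because $u$ passes through $(x_j,0)$. It has no closed component, since $\pi$ and $z$ would both be constant there. Also $\pi$ is a local diffeomorphism along $\partial S_j$. So $\pi:S_j\to F'_j$ is a branched cover of some degree $n_j\ge1$, and by Riemann–Hurwitz
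$$\chi(S_j)\le-4n_j .$$
At most $n_j$ boundary circles of $S_j$ lie over the new circle. Every other boundary circle $c$ satisfies
$$\int_cu^*\Lambda\ge b_0-\ell^2>0,\tag{1}$$
because a closed plane curve of length at most $\ell$ encloses signed area at most $\ell^2$ in absolute value.

**Step 4: Euler characteristic.** Remove from $\Sigma$ the interiors of the $S_j$, for all good $j$. The remaining components with positive Euler characteristic are spheres and discs. There are at most $d$ spheres, and at most $\sum n_j$ discs are attached over new circles.

A disc attached over an old circle cannot map into $V$, since by (1) and Stokes' theorem it would have negative area. By (M), there are at most $d\kappa/\hbar$ such discs. Therefore
$$-2K\le\chi(\Sigma)\le-3\sum_{j\text{ good}}n_j+2d+\frac{d\kappa}{\hbar}\le-3K+d\Big(\frac{6\kappa}a+2+\frac\kappa\hbar\Big).$$
Since $d\le\sqrt{2K}$, we obtain $K\le2(6\kappa/a+2+\kappa/\hbar)^2$. ∎

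## 3. Legendrian graphs

Call a contact form $\alpha$ *admissible* if $g^*\alpha=f\lambda$ for a diffeomorphism $g$ and a function $f$ with $\rho^{-1}\le f\le\rho$. For such $\alpha$, the manifold $([1,\rho]\times M,r\alpha)$ embeds in $(V',\Lambda)$, preserving the $1$-forms. We prove Theorem C in a uniform form.

**Proposition 2.** *Theorem C holds for all admissible forms $\alpha$, with a single constant $C$.*

*Proof.* Let $\psi_t$ be the Reeb flow of $\alpha$. By hypothesis, $(x,t)\mapsto\psi_t(x)$ is injective on $G\times[-\delta/2,\delta/2]$.

**A ribbon.** At each vertex choose coordinates with $\alpha=dt+\frac12(x\,dy-y\,dx)$. Along an edge with parameter $s$ starting at this vertex, $t=O(s^2)$. Slide the ends of the edges along the flow, using a cutoff at a small scale. This gives a graph $G'$ with the following properties:

* near each vertex, $G'$ lies in the disc $\{t=0\}$;
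* $\alpha|_{G'}$ is exact, and $\int_{G'}|\alpha|$ is as small as we wish;
* the flow map is injective on $G'\times[-\delta/3,\delta/3]$.

Sufficiently small circles about a vertex meet each edge germ once, transversally. Form a surface $F\supset G'$ from small round discs at the vertices and thin bands along the edges, all transverse to the Reeb field, and round the corners. Orient $F$ by $d\alpha$. Then $\chi(F)=1-b_1(G)$.

The flow map on $F\times[-\delta/3,\delta/3]$ is an immersion that is injective on the compact set $G'\times[-\delta/3,\delta/3]$. If we take the discs small and then the bands thin, it is an embedding, and $\int_{\partial F}|\alpha|\le\delta/12$.

Each boundary circle $c$ cobounds a component of $F\setminus G'$ with a closed edge path. Since $\alpha|_{G'}$ is exact, $\int_c\alpha$ is the area of that component. In particular it is positive.

Parametrize $c$ by $s\in[0,1]$ and put $h(s)=s\int_c\alpha-\int_0^s c^*\alpha$. Extend $h$ from $\partial F$ to $F$ with $|h|\le\delta/6$. Then $\beta=\alpha|_F+dh$ is pointwise positive on $\partial F$. So its Liouville field $Z$ points outward, and the flow $Z^s$ is defined for all $s\le0$.

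**A product.** For $(r,t)\in[1,\rho]\times[-\delta/6,\delta/6]$ define
$$\iota(x,r,t)=\big(r,\psi_{t+h(x')}(x')\big),\qquad x'=Z^{-\log r}(x).$$
This is an embedding. Since $\beta(Z)=0$ and $(Z^s)^*\beta=e^s\beta$, we have $\iota^*(r\alpha)=\beta+r\,dt$.

The rectangle contains a symplectically embedded closed round disc of area $(\rho-1)\delta/6$. Proposition 1 now gives the bound. ∎

## 4. Proof of Theorem B

Let $R$ be the Reeb field of $\lambda$, and assume that $L$ has finitely many primitive chords.

All chords of $L$ have length at least some $\ell_0>0$. The set $X\subset L$ of endpoints of chords is finite, because each such point is an endpoint of a primitive chord. Hence the union $\Gamma$ of the periodic orbits meeting $L$ intersects $L$ in a finite set. Also, only finitely many chords lie on nonperiodic orbits. Let $\ell_1\ge\ell_0$ bound their lengths.

**Lemma 3.** $\Gamma\neq\emptyset$.

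*Proof.* First, $L$ has a chord. In case (a) this is the theorem of Hutchings and Taubes [HT] that every Legendrian knot in a closed contact $3$-manifold has a chord.

In case (b) we use Mohnke's argument [Mo]. Suppose there is no chord, and take an embedded loop in $[1,\rho]\times\mathbb R$ enclosing area $a$. The points $(r,\phi_t(x))$, with $x\in L$ and $(r,t)$ on the loop, form an embedded Lagrangian torus in $V$ with period group $a\mathbb Z$. By Chekanov's theorem [Ch], its displacement energy is at least $a$. This is impossible for large $a$, since $V$ is bounded.

Now suppose $\Gamma=\emptyset$. Then $\mathcal T=\{t\in\mathbb R:\phi_t(L)\cap L\ne\emptyset\}$ is finite, with maximum $\ell>0$. The union $G_m=\bigcup_{j=0}^m\phi_{j\ell}(L)$ is a connected Legendrian graph with $b_1(G_m)\ge m+1$. Its chord lengths lie in the closed discrete set $\mathcal T+\ell\mathbb Z$, which does not depend on $m$. For large $m$ this contradicts Theorem C. ∎

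The points of $L\cap\Gamma$ cut $L$ into arcs. Let $A:[0,1]\to L$ be any one of them. Let $p_1=A(0)$ and $p_2=A(1)$ lie on the periodic orbits $\gamma_1$ and $\gamma_2$, of periods $T_1,T_2\ge\ell_0$. For now we allow $\gamma_1=\gamma_2$ and $p_1=p_2$. Set
$$S(a,t)=\phi_t(A(a)),\qquad \delta=\min(1,\ell_0/10).$$
Then $S$ is an immersion and $S^*\lambda=dt$.

### 4.1 Deforming the contact form

We use closed $1$-forms $\eta$ with rational periods, of two types.

* **Type I.** The form $\eta$ is defined on all of $M$. We then put $P=\emptyset$.
* **Type II.** The form $\eta$ is defined on $M\setminus P$, where $P\neq\gamma_2$ is a rationally null-homologous periodic orbit, and $\eta$ is dual to a rational Seifert chain of $P$. Thus $\int_\gamma\eta=\operatorname{lk}(\gamma,P)$ for rationally null-homologous $\gamma$.

In case (b), we subtract an exact form so that $\eta$ vanishes near the singular points.

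For type II, choose tubular coordinates $(s,r,\theta)$ around $P$. Here $s$ restricts to time along $P$, and $(r,\theta)$ are positively oriented polar coordinates with $\theta\in\mathbb R/\mathbb Z$. We may assume that in the tube
$$\lambda(\partial_s)\ge\tfrac12,\qquad \eta=d\theta+v(s)\,ds .$$
If $P=\gamma_1$, we use a Darboux flow box centred at $p_1$ to arrange in addition that
$$\lambda=ds+r^2d\theta\quad\text{and}\quad v=0\qquad\text{on the box }\{|s|\le T_1/4\}.\tag{2}$$

For small $r_0>0$, let $b(r)$ be smooth and nondecreasing, equal to $0$ near $0$ and to $1$ for $r\ge r_0/2$. Define $\eta_0=b(r)\,d\theta+v(s)\,ds$ in the tube and $\eta_0=\eta$ elsewhere. For type I put $\eta_0=\eta$.

Since $R$ is tangent to $P$, the function $d\theta(R)$ is bounded. So there is a constant $C_0$, independent of $r_0$, that bounds $|\eta(R)|$, $|\eta_0(R)|$ and $|\eta_0(\partial_s)|$.

**Lemma 4.** *There is $\varepsilon_0>0$, independent of $r_0$, such that $\lambda+\varepsilon\eta_0$ is an admissible contact form for $0\le\varepsilon\le\varepsilon_0$.*

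*Proof.* Put $\alpha_\varepsilon=\lambda+\varepsilon\eta_0$ and assume $\varepsilon_0C_0\le1/4$. We have $d\eta_0=\iota_{g\partial_s}(\lambda\wedge d\lambda)$ for a function $g\ge0$ supported in the tube, with $g=0$ for type I. Hence $d\alpha_\varepsilon=\iota_{Y}(\lambda\wedge d\lambda)$ for $Y=R+\varepsilon g\partial_s$. Moreover
$$\alpha_\varepsilon(Y)\ge\tfrac14(1+\varepsilon g),\qquad|\eta_0(Y)|\le C_0(1+\varepsilon g).$$
So $\alpha_\varepsilon$ is a contact form, and its Reeb field $R_\varepsilon$ satisfies $|\eta_0(R_\varepsilon)|\le4C_0$.

Gray's isotopy $\Phi_\varepsilon$ satisfies $\Phi_\varepsilon^*\alpha_\varepsilon=f_\varepsilon\lambda$, with $\partial_\varepsilon\log f_\varepsilon=\eta_0(R_\varepsilon)\circ \Phi_\varepsilon$. Its generator vanishes where $\eta_0$ does, so it also exists in case (b). It now suffices to require $4C_0\varepsilon_0\le\log\rho$. ∎

Write $S^*\eta=dh$ with $h(1,0)=0$. The function $h$ is smooth on $[0,1]\times\mathbb R$. This holds even when $P=\gamma_1$, because $\partial_aS$ is not tangent to $\gamma_1$, so the polar angle extends smoothly to $a=0$.

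Let $C_1=\max_a|h(a,0)|$. Shrink $\varepsilon_0$ so that also
$$\varepsilon_0(2C_1+C_0\ell_1)\le\ell_0/2,\qquad\varepsilon_0(C_1+3)\le\delta .\tag{3}$$

For $0\le\varepsilon\le\varepsilon_0$ put $\tau=t+\varepsilon h$. Then $S^*(\lambda+\varepsilon\eta)=d\tau$ and $\frac34\le\partial_t\tau\le\frac54$. The level sets of $\tau$ are graphs over $[0,1]$, and their images are Legendrian for $\lambda+\varepsilon\eta$. The Reeb flow of this form is a time change of $\phi$. It preserves $a$ and increases $\tau$ at unit speed.

**Lemma 5.** *Let $T>3\ell_1$ and $e_j=S(\{\tau=jT\})$. The interiors of the arcs $e_j$ are embedded and pairwise disjoint. No Reeb segment of $\lambda+\varepsilon\eta$ of length in $(0,\delta]$ joins two of their interior points.*

*Proof.* Suppose $S(a,t)=S(a',t')$, with $0<a<1$ and $(a,t)\ne(a',t')$. The orbit through this point is nonperiodic. So $0<a'<1$, and $\ell=t-t'$ satisfies $\ell_0\le|\ell|\le\ell_1$.

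Since $\partial_th=\eta(R)\circ S$, we have $h(a,t)-h(a',t')=h(a,\ell)-h(a',0)$. This is at most $2C_1+C_0\ell_1$ in absolute value. By (3),
$$\ell_0/2\le|\tau(a,t)-\tau(a',t')|\le2\ell_1 .$$
An intersection or a short segment would give such a pair with difference at most $\delta$ or at least $T-\delta$. Both are impossible. ∎

### 4.2 The periods stay incommensurable

**Lemma 6.** *The ratio $T_1/T_2$ is irrational. Both $\gamma_i$ are rationally null-homologous, and both have linking number zero with every other rationally null-homologous periodic orbit.*

*Proof.* Suppose $T_1/T_2$ is rational. Take $\varepsilon=0$ and a common multiple $T>3\ell_1$ of the periods. Then $e_0,\dots,e_m$ all run from $p_1$ to $p_2$, and they form a connected Legendrian graph with $b_1\ge m$. Chords between its vertices have length at least $\ell_0$. Together with Lemma 5, this shows that the graph has no chord of length at most $\delta$. For large $m$ this contradicts Theorem C. So $T_1/T_2\notin\mathbb Q$, and in particular $\gamma_1\ne\gamma_2$.

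Now let $\eta$ be of type I, or of type II with $P\ne\gamma_1,\gamma_2$. Put $n_i=\int_{\gamma_i}\eta\in\mathbb Q$. It suffices to prove $n_1=n_2=0$.

If not, then $n_1T_2\ne n_2T_1$. So $(T_1+\varepsilon n_1)/(T_2+\varepsilon n_2)$ is nonconstant in $\varepsilon$, and is rational for some $\varepsilon\in(0,\varepsilon_0]$. Let $T>3\ell_1$ be a common multiple of the two deformed periods $T_i+\varepsilon n_i$.

The arcs $e_0,\dots,e_m$ now have a common initial point on $\gamma_1$ and a common endpoint on $\gamma_2$. The deformed periods exceed $\delta$. By Lemma 5, the resulting graph has no chord of length at most $\delta$ for $\lambda+\varepsilon\eta$.

Choose $r_0$ so small that the tube $\{r\le r_0\}$ misses the compact set $S(\{-\delta\le\tau\le mT+\delta\})$. Then the graph is Legendrian, and has no such chord, for the admissible form $\lambda+\varepsilon\eta_0$. For large $m$ this contradicts Proposition 2. ∎

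### 4.3 The two orbits are linked

**Lemma 7.** $\operatorname{lk}(\gamma_1,\gamma_2)\ne0$.

*Proof.* Suppose the linking number is zero. Take $\eta$ of type II with $P=\gamma_1$, so that $\int_{\gamma_2}\eta=0$. Put $\nu=\int_0^{T_1}v\,ds\in\mathbb Q$, and fix an integer $m>C\delta^{-2}$. We will build a graph with $b_1=m$ that contradicts Proposition 2.

**Step 1: the order of the sheets at $\gamma_1$.** For $n\in\mathbb Z$, the germ of $a\mapsto S(a,nT_1)$ at $a=0$ lies in the box (2). It projects to a regular arc germ $c_n$ at the origin of the $(r,\theta)$-disc. After a rotation of the coordinate $\theta$, the function
$$\theta_n=h(\cdot,nT_1)-n\nu$$
is a real lift of the angle along $c_n$. We regard it as a function of small $r\geq 0$.

Distinct germs $c_n$ meet only at the origin, because $X$ is finite. So the germs $\theta_n+l$, for $n,l\in\mathbb Z$, are totally ordered by their values at small $r>0$. The lifted local return map of $\gamma_1$ preserves orientation, and hence preserves this order. It sends $\theta_n+l$ to $\theta_{n+1}+l$.

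Let $\Theta=\lim\theta_n(0)/n$. This is the translation number of the lifted action of the linearized return map on directions.

Suppose that integers $q\ge1$ and $p$ satisfy $|q\Theta-p|<1/m$, and put $\vartheta_j=\theta_{jq}-jp$. Then for small $r>0$,
$$\vartheta_0,\dots,\vartheta_m\ \text{ is strictly monotone, and }\ |\vartheta_m-\vartheta_0|<1 .\tag{4}$$
Monotonicity follows from invariance of the order. The inequality holds because a lifted circle homeomorphism with translation number in $(-1,1)$ moves every point by less than $1$. Let $\varsigma=1$ if the sequence increases, and $\varsigma=-1$ if it decreases.

**Step 2: choice of parameters.** We claim that we can choose such $q,p$, together with $\varepsilon\in(0,\varepsilon_0]$ and $k\in\mathbb N$, so that $T:=kT_2>3\ell_1$ and
$$w:=kT_2-qT_1-\varepsilon(p+q\nu)\quad\text{satisfies}\quad0<\varsigma w<\varepsilon/m .\tag{5}$$

First suppose $\Theta+\nu\ne0$. There are pairs $(q,p)$ as in Step 1 with $q$ arbitrarily large, and along them $|p+q\nu|\to\infty$. As $\varepsilon$ runs through $[\varepsilon_0/2,\varepsilon_0]$, the number $qT_1+\varepsilon(p+q\nu)$ then sweeps out an interval longer than $T_2$. So we can arrange $w=\varsigma\varepsilon_0/(4m)$. Since $|\Theta+\nu|\le C_0T_1$, we have $kT_2\ge\frac34qT_1-2\varepsilon_0$, which is large.

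Now suppose $\Theta=-\nu=p_0/q_0$ with $q_0\geq 1$. Take $\varepsilon=\varepsilon_0$ and $(q,p)=n(q_0,p_0)$ with $n\ge1$. The sign $\varsigma$ does not depend on $n$, and $w=kT_2-nq_0T_1$. Since $T_1/T_2$ is irrational, (5) holds for suitable arbitrarily large $n$ and $k$. This proves the claim.

**Step 3: the arcs.** Consider $e_0,\dots,e_m$ for these $\varepsilon$ and $T$. They all end at $p_2$, since $\int_{\gamma_2}\eta=0$.

For $|s|\le T_1/4$ we compute
$$\tau(0,jqT_1+s)-jT=s+\varepsilon\vartheta_j(0)-jw .$$
So $e_j$ starts in the box, over the germ $c_{jq}$, at height $s=jw-\varepsilon\vartheta_j(0)$. By (4) and (5), this height is at most $\varepsilon(C_1+2)$ in absolute value.

Let $s_j$ be the height at which the initial segment of $e_j$ reaches $r=r_0$, and from now on write $\vartheta_j$ for $\vartheta_j(r_0)$. For small $r_0$ we have $|s_j|\le\delta$, by (3). Moreover
$$s_j+\varepsilon\vartheta_j\to jw\qquad\text{as }r_0\to0.\tag{6}$$

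For small $r_0$, the rest of each $e_j$ stays outside the closed tube $\{r\le r_0\}$ under the Reeb flow of $\lambda+\varepsilon\eta$, for times in $[-\delta,\delta]$. To see this, fix a small $a_*>0$. Points with $a\le a_*$ move vertically in the box, and their radius increases with $a$. Points with $a\ge a_*$ sweep out a compact set disjoint from $\gamma_1$.

**Step 4: joining the arcs inside the tube.** Let $\alpha=\lambda+\varepsilon\eta_0$. In the box,
$$\alpha=ds+(r^2+\varepsilon b(r))\,d\theta,$$
and the Reeb field is $\partial_s$.

Choose a smooth nondecreasing function $\chi$ on $[0,r_0]$ with $\chi=0$ on $[0,r_0/2]$ and $\chi(r_0)=1$. Put
$$B=\int_0^{r_0}(r^2+\varepsilon)\,d\chi,\qquad\xi_j=\vartheta_j+s_j/B .$$
As $r_0\to0$ we have $B\to\varepsilon$, so $\xi_j\to jw/\varepsilon$ by (6). By (5), for small $r_0$ the sequence $\xi_j$ is strictly monotone in the same direction as $\vartheta_j$, and $|\xi_m-\xi_0|<1$. Together with (4), this shows that the plane arcs
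$$\theta=(1-\chi(r))\,\xi_j+\chi(r)\,\vartheta_j,\qquad0\le r\le r_0,$$
meet only at the origin.

Lift them to $\alpha$-Legendrian arcs starting at $p_1$. Along the $j$-th lift, $s$ varies monotonically from $0$ to $B(\xi_j-\vartheta_j)=s_j$. So this lift can replace the initial segment of $e_j$. Counting the junctions as vertices, we obtain a connected $\alpha$-Legendrian graph $G$ with $b_1(G)=m$.

The part of $G$ in the closed tube projects injectively to the disc, and it moves vertically within the box for time $\delta$. So no chord of length at most $\delta$ starts there. The rest of $G$ stays outside the tube for that time, and there $\alpha=\lambda+\varepsilon\eta$. By Lemma 5, and since $T_2>\delta$, no such chord starts there either. This contradicts Proposition 2. ∎

**End of the proof of Theorem B.** Lemmas 6 and 7 apply to every arc of $L\setminus\Gamma$. Suppose one arc joins $\gamma_1$ to $\gamma_2$, and the next joins $\gamma_2$ to $\gamma_3$. Then $\gamma_3\ne\gamma_2$ is rationally null-homologous and $\operatorname{lk}(\gamma_2,\gamma_3)\ne0$. Lemma 6 for the first arc forces $\gamma_3=\gamma_1$. Going around $L$ gives $\Gamma=\gamma_1\cup\gamma_2$. Assertions 1–3 are Lemmas 6 and 7. ∎

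## 5. Proof of Theorem A

### 5.1 Known facts

Write $H=\frac12\big((p_1+q_2)^2+(p_2-q_1+\mu)^2\big)+U(q)$. Let $d$ be the distance from $O$ to the first Lagrange point.

**(R1)** [AFKP, §5] On the circle $|q|=d$ we have $U\ge c_1$, with equality only at the Lagrange point. On $0<|q|\le d$, the second radial derivative of $U$ is at most $-1$.

**(R2)** [AFKP, Theorem A and its proof; see also BF] For $c$ slightly above $c_1$, the Moser-regularized bounded component is $\mathbb{RP}^3\#\mathbb{RP}^3$. It has a contact form whose differential is the restricted symplectic form, and for which the collision circles are Legendrian.

**(R3)** [Bi; LS1, Theorem 1.5] For $c\le c_1$, and for $c$ slightly above $c_1$, each primary has a retrograde orbit. This is a collision-free periodic orbit in the bounded region around that primary, whose projection is a simple closed curve around that primary alone.

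**(R4)** [Mos, Rü] The point $L_1$ is an analytic saddle-centre. Near it there are symplectic coordinates $(x,y,\zeta)\in\mathbb R^2\times\mathbb C$ in which $H-c_1$ is a function of $xy$ and $|\zeta|^2$, with both partial derivatives nonzero at the origin.

Choose $\epsilon(\mu)$ so that (R2) and (R3) hold for $c_1<c<c_1+\epsilon(\mu)$.

### 5.2 The hypersurface in $\mathbb R^4$

**The case $c\le c_1$.** Use Levi-Civita coordinates $q=z^2$, $p=w/(2\bar z)$. The function $|z|^2(H-c)$ is smooth near $z=0$, and equals $|w|^2/8-(1-\mu)$ at $z=0$. Let $M$ be its zero set over $|q|\le d$.

A ray in the $(z,w)$-space with $z\neq0$ corresponds to a ray in $q$ with $p$ fixed. By (R1), $H$ is concave in $|q|\in(0,d]$ along this ray. It is analytic, tends to $-\infty$ at $0$, and is at least $c_1$ at $|q|=d$, with equality only at $L_1$.

So each such ray meets $M$ exactly once, and transversally except at the two lifts of $L_1$ when $c=c_1$. The rays in $\{z=0\}$ also meet $M$ once and transversally. Hence $M$ is of kind (a) for $c<c_1$, and of kind (b) for $c=c_1$.

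The circle $L=M\cap\{z=0\}$ is Legendrian. Put $\sigma(z,w)=(-z,-w)$.

**The case $c_1<c<c_1+\epsilon(\mu)$.** Use Birkhoff's regularization, which is the cotangent lift of $q=\frac12+\frac14(z+z^{-1})$. Near each primary it is the Levi-Civita map, up to a holomorphic change of $z$. It gives a closed connected hypersurface
$$M\subset T^*(\mathbb C\setminus\{0\})\subset\mathbb R^4$$
that doubly covers the manifold in (R2). With the pulled-back contact form, $M$ is of kind (a).

Let $L=M\cap\{z=-1\}$ be the Legendrian circle over $O$, and let $\sigma$ be the deck involution.

**In both cases,** $\sigma$ acts freely and preserves $\lambda$ and $L$. The Reeb flow is a time change of the regularized flow. Primitive chords of $L$ correspond two-to-one to trajectories from a collision with $O$ to the next collision with $O$. For $c\le c_1$ these trajectories stay in $|q|\le d$, so they are consecutive collision orbits.

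It remains to prove that $L$ has infinitely many primitive chords.

### 5.3 Collision orbits asymptotic to $L_1$

Let $c=c_1$, and suppose that some collision orbit converges to $L_1$ in forward or backward time. We work in $M/\sigma$.

By (R4), the critical level near $L_1$ is a double cone, and $M/\sigma$ is one of its halves. This half contains one stable branch and one unstable branch of $L_1$. The reversing symmetry $(q_1,q_2,p_1,p_2)\mapsto(q_1,-q_2,-p_1,p_2)$ interchanges them. So both branches contain a collision.

Take small sections $\{x=\text{const}\}$ and $\{y=\text{const}\}$ across the two branches, each with coordinate $\zeta$. The quantities $xy$ and $|\zeta|$ are conserved. As $\zeta\to0$, the passage time between the sections tends to infinity, while the angular speed of $\zeta$ tends to a nonzero constant. So the passage map is
$$\zeta\mapsto e^{ig(|\zeta|)}\zeta,$$
where $g$ is continuous and $|g(r)|\to\infty$ as $r\to0$.

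Flow short arcs of the collision circle forward to the incoming section and backward to the outgoing section. This gives two regular arcs issuing from $\zeta=0$. Write them as $\arg\zeta=\theta_{\rm in}(r)$ and $\arg\zeta=\theta_{\rm out}(r)$, where $r=|\zeta|$. Both functions have finite limits at $r=0$.

By the intermediate value theorem, $\theta_{\rm in}(r)+g(r)-\theta_{\rm out}(r)\in2\pi\mathbb Z$ for infinitely many $r$. So infinitely many points of $L$ return to $L$, and there are infinitely many primitive chords.

We may therefore assume that no orbit through $L$ converges to a singular point in either time direction. Each such orbit then has nonsingular limit points in both directions. Near those points the Reeb time and the regularized time are comparable. So the orbit exists for all Reeb time, as Theorem B requires.

### 5.4 Conclusion

Suppose $L$ has finitely many primitive chords, and let $\gamma_1,\gamma_2$ be given by Theorem B. The involution $\sigma$ permutes these two orbits. Their periods differ, so $\sigma(\gamma_1)=\gamma_1$.

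Let $N=M/\sigma$. The image $\bar\gamma_1\subset N$ has connected preimage in the double cover $M$. Hence its class in $H_1(N;\mathbb Z)$ is nonzero.

The manifold $N$ is homeomorphic to $\mathbb{RP}^3$ or to $\mathbb{RP}^3\#\mathbb{RP}^3$, so $H_1(N;\mathbb Z)$ is $\mathbb Z/2$ or $(\mathbb Z/2)^2$. The winding number modulo $2$ about a primary defines a homomorphism on this group, namely the monodromy of the corresponding Levi-Civita cover. It follows that the retrograde orbits of (R3) contained in $N$ generate $H_1(N;\mathbb Z)$.

The linking pairing $H_1(N;\mathbb Z)\times H_1(N;\mathbb Z)\to\mathbb Q/\mathbb Z$ is nondegenerate. The retrograde orbits are collision-free, hence disjoint from $\bar\gamma_1$. So one of them, $\bar P$, satisfies $\operatorname{lk}(\bar\gamma_1,\bar P)\notin\mathbb Z$.

Since $\bar P$ winds once around exactly one branch point, its preimage $P\subset M$ is a single periodic orbit. It misses $L$, so $P\neq\gamma_1,\gamma_2$. Lifting a rational Seifert chain of $\bar P$ shows that $P$ is rationally null-homologous and that
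$$\operatorname{lk}(\gamma_1,P)=2\operatorname{lk}(\bar\gamma_1,\bar P)\ne0 .$$
This contradicts Theorem B(3). So $L$ has infinitely many primitive chords.

The last assertion of part 2 follows by stopping each trajectory at its first collision with either primary. Replacing $\mu$ by $1-\mu$ interchanges $O$ and $E$. ∎
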